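\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Fb}{\overline{\mathbb F}_p}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\QZ}{\mathbb Q_\ell/\mathbb Z_\ell}
\newcommand{\G}{\mathcal G}
\newcommand{\A}{\mathcal A}
\newcommand{\OO}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\nH}{H_{\mathrm{nr}}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Br}{\operatorname{Br}}

\title{Unramified cohomology classes induced from finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bogomolov and Tschinkel proved that, over $\Fb$, every unramified class of degree at least two comes from an unramified class of a finite group. We settle the corresponding problem over every algebraically closed field $k$. An $\ell$-primary class of degree at least two comes from a finite group if and only if it is unramified at all valuations of residue characteristic different from $\ell$, including those which are non-trivial on $k$. Thus their theorem extends to varieties over $\Qb$ with good reduction outside $\ell$. It fails over $\C$, already for unirational fourfolds. For the Brauer group, we also determine which classes come from central extensions of abelian groups.
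\end{abstract}

\section{Introduction}

Let $k$ be an algebraically closed field and let $\ell$ be a prime invertible in $k$. We write $\Lambda$ for $\Z/\ell^m$ or $\QZ$. We fix a compatible system of $\ell$-power roots of unity and omit Tate twists. For a field $K\supset k$, the group $\nH^n(K,\Lambda)$ consists of the classes in $H^n(K,\Lambda)$ with zero residue at every discrete valuation of rank one which is trivial on $k$. If $K$ is the function field of a smooth proper variety $X$, this is the birational invariant $H^0(X,\mathcal H^n(\Lambda))$ of the Bloch--Ogus spectral sequence (\cite{BO}, \cite{CT}).

Let $G$ be a finite group and let $V$ be a faithful representation of $G$ over $k$. A class $a\in\nH^n(k(V)^G,\Lambda)$ can be evaluated on any $G$-torsor $E$ over any field $K\supset k$, which gives a class
$$a(E)\in \nH^n(K,\Lambda).$$
We say that the classes obtained in this way are \emph{induced from} $G$.

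The groups $\nH^n(k(V)^G,\Lambda)$ were used by Saltman \cite{Sa}, Bogomolov \cite{Bo} and Peyre \cite{Pe} to give counterexamples to Noether's problem. Bogomolov and Tschinkel \cite{BT14} discovered that they are universal when $k=\Fb$. Namely, every unramified class of degree $n\geq2$ on a function field over $\Fb$ is induced from a finite $\ell$-group of \emph{class two}, that is, from a central extension of an abelian group. To our knowledge, it had not been decided whether finite groups are universal over $\C$ or over $\Qb$.

We determine the classes induced from finite groups for every $k$ and every $K\supset k$. In degree $n\geq 2$, they are exactly the classes which are unramified at all Krull valuations of $K$ of residue characteristic different from $\ell$, and an $\ell$-group always suffices (Theorem \ref{main}). These valuations need not be trivial on $k$, so the criterion is a condition of good reduction. The proof is in Section \ref{app}. It combines a compactness argument with the description of centralizers in Galois groups by valuations, recalled in Section \ref{rem}. This general plan goes back to \cite{BT14}. Here we use the whole maximal pro-$\ell$ Galois group, and the form of the group-theoretic residues is that of \cite{Pe}.

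In Section \ref{ex} we work out the consequences in characteristic zero. Finite groups account for all the unramified cohomology, in degree at least two, of varieties over $\Qb$ with good reduction outside $\ell$ (\ref{good}). They account for none of the Brauer group of a very general product of two elliptic curves, and they miss a Brauer class on an explicit unirational fourfold (\ref{bad}). Finally, in \ref{two} we show that a class which is also unramified at the valuations of residue characteristic $\ell$ is induced from a group of class two. We prove the converse in degree $2$, and leave it open in higher degree. It follows that over $\C$, unlike over $\Fb$, groups of class two do not even account for the Brauer classes of the fields $k(V)^G$.

\section{Reminders on valuations and Galois groups}\label{rem}

The statements in this section are known. Our general references are \cite{Ef} and \cite{EP}. Let $K$ be a field containing $k$. We write $K(\ell)$ for its maximal pro-$\ell$ extension and $\G_K=\mathrm{Gal}(K(\ell)/K)$.

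\begin{enumerate}
\item\label{symb} \textbf{Symbols.} By the norm residue theorem \cite{Vo}, we have
$$K^M_n(K)\otimes\Lambda\simeq H^n(K,\Lambda)\simeq H^n(\G_K,\Lambda).$$
By Kummer theory, the abelianization of $\G_K$ is $\A_K=\Hom(K^*,\Z_\ell)$. This is a product of copies of $\Z_\ell$, and $H^n(\A_K,\Lambda)=(\bigwedge^nK^*)\otimes\Lambda$. Since $-1$ is divisible, we have $\{x,x\}=0$ in cohomology. Hence $H^n(K,\Lambda)=0$ for $n\geq2$ if $\G_K$ is procyclic.

\item\label{res} \textbf{Residues.} A \emph{valuation} is a Krull valuation of any rank, possibly trivial, with arbitrary restriction to $k$. We write $\OO_v$, $\m_v$, $\kappa(v)$ and $\Gamma_v$ for its ring, maximal ideal, residue field and value group. The residue field of $k$ is an algebraically closed subfield of $\kappa(v)$.

A class $\alpha\in H^n(K,\Lambda)$ is \emph{unramified at} $v$ if it is a sum of symbols whose entries are all units and of symbols with an entry in $1+\m_v$.

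Choose $(t_j)_{j\in J}$ in $K^*$, with $J$ ordered, whose values form a basis of $\Gamma_v/\ell$. For a finite subset $S\subset J$, let $t_S$ be the symbol formed by the $t_j$, $j\in S$. Modulo symbols with an entry in $1+\m_v$, every class has a unique expansion
\begin{equation}\label{exp}
\alpha=\sum_{S}\alpha_S\cdot t_S,\qquad \alpha_S\in K^M_{n-|S|}(\kappa(v))\otimes\Lambda
\end{equation}
(\cite{Ef}, Ch.\ 26). Thus $\alpha$ is unramified at $v$ if and only if $\alpha_S=0$ for all $S\neq\emptyset$. For a discrete valuation this is the usual condition. We will use two consequences.
\begin{itemize}
\item[(a)] Let $w$ be a valuation of an extension $L/K$. If $\alpha$ is unramified at $w|_K$, then $\alpha_L$ is unramified at $w$.
\item[(b)] The converse holds if $L$ is an algebraic extension, of degree prime to $\ell$, of the henselization of $K$. Indeed, the values of the $t_j$ remain a basis, and restriction is injective on the groups containing the $\alpha_S$.
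\end{itemize}

\item\label{tame} \textbf{Tame valuations.} We call $v$ \emph{tame} if $\ell\in\OO_v^*$. Let $I_v\subset D_v\subset\G_K$ be the inertia and decomposition groups of an extension of a tame valuation $v$ to $K(\ell)$. Then $I_v$ is central in $D_v$, and the Kummer characters of the $t_j$ give a decomposition
$$D_v= I_v\times\G_{\kappa(v)},\qquad I_v\simeq\Z_\ell^J .$$
The expansion (\ref{exp}) is the K\"unneth decomposition of $\alpha|_{D_v}$. So $\alpha$ is unramified at $v$ if and only if $\alpha|_{D_v}$ is inflated from $D_v/I_v$.

The valuation $v$ is \emph{$\ell$-henselian} if $D_v=\G_K$. For tame $v$, this is equivalent to $1+\m_v\subset K^{*\ell}$ (\cite{EP}, \S4.2).

\item\label{EK} \textbf{Central elements} (Engler--Nogueira \cite{EN} for $\ell=2$, Engler--Koenigsmann \cite{EK} for odd $\ell$; see also \cite{Ko}). Let $F$ be a field of characteristic different from $\ell$ containing all $\ell$-power roots of unity. Suppose that $\G_F$ is not procyclic and has a non-trivial closed normal abelian subgroup. Then $F$ has a non-trivial tame $\ell$-henselian valuation.

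\item\label{pairs} \textbf{Commuting pairs} (Bogomolov--Tschinkel \cite{BT02}; for arbitrary fields, the main theorem on C-pairs of Topaz \cite{To}). Suppose that $f,h\in\A_K$ satisfy
\begin{equation}\label{cpair}
f(x)h(1-x)=f(1-x)h(x)\quad\text{for all }x\neq0,1.
\end{equation}
Then there is a valuation $v$ of $K$ such that $f$ and $h$ vanish on $1+\m_v$ and their restrictions to $\OO_v^*$ are linearly dependent over $\Z_\ell$. This valuation need not be tame.

\item\label{inv} \textbf{Invariants of a finite group.} An \emph{unramified invariant} of $G$ assigns to each $G$-torsor $E$ over a field $K\supset k$ a class $a(E)\in\nH^n(K,\Lambda)$, compatibly with extension of fields. Evaluation on the generic torsor identifies the group of these invariants with $\nH^n(k(V)^G,\Lambda)$ (\cite{GMS}, Part I, Appendix C; \cite{BM}, \S5).

Twisting $V$ by $E$ gives a purely transcendental extension $K(V_E)$ of $K$ which contains $k(V)^G$. Over this field, $E$ and the generic torsor become isomorphic.

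\item\label{inert} \textbf{Group-theoretic residues} (cf.\ \cite{Pe}). Let $\Pi$ be a pro-$\ell$ group, let $g\in\Pi$, and let $Z(g)$ be its centralizer. Consider the homomorphisms
$$\mu_g,\ \mathrm{pr}:\Z_\ell\times Z(g)\to Z(g)\subset\Pi,\qquad \mu_g(i,z)=g^iz,\quad \mathrm{pr}(i,z)=z.$$
We say that $a\in H^n(\Pi,\Lambda)$ is \emph{inert at} $g$ if $\mu_g^*a=\mathrm{pr}^*a$, and \emph{inert} if this holds for every $g$. If $\varphi:\Pi'\to\Pi$ is a homomorphism and $a$ is inert at $\varphi(g')$, then $\varphi^*a$ is inert at $g'$.

An inert class $a$ of a finite $\ell$-group $G$ defines an unramified invariant. Indeed, let $\rho:\G_K\to G$ be a torsor and let $v$ be a discrete valuation trivial on $k$. Then $\rho^*a|_{D_v}$ is inert at a generator of $I_v\simeq\Z_\ell$. Restricting the defining equality to $\Z_\ell\times\G_{\kappa(v)}$ shows that it is inflated from $\G_{\kappa(v)}$.

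\textit{Example.} The inert classes in $H^2(G,\QZ)$ are the central extensions in which commuting elements of $G$ have commuting lifts. They form the Bogomolov multiplier $B_0(G)$, which is equal to $\nH^2(k(V)^G,\QZ)$ by \cite{Bo}.
\end{enumerate}

\section{Application to classes induced from finite groups}\label{app}

We first show that inertness descends to a finite level. We then examine the centralizers in $\G_K$.

\begin{lem}\label{comp}
Let $\Pi$ be a pro-$\ell$ group, let $N_0$ be an open normal subgroup and let $a_0\in H^n(\Pi/N_0,\Lambda)$. Suppose that the inflation of $a_0$ to $\Pi$ is inert. Then its inflation to $\Pi/N$ is inert for some open normal subgroup $N\subset N_0$.
\end{lem}

\begin{proof}
For $N\subset N_0$ open and normal, let $a_N$ be the inflation of $a_0$ to $\Pi/N$. Let $B_N\subset\Pi/N$ be the set of elements at which $a_N$ is not inert. If $N'\subset N$, then $B_{N'}$ maps into $B_N$, by \ref{rem}.\ref{inert}.

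Suppose that every $B_N$ is non-empty. As these sets are finite, there is an element $g=(g_N)$ in $\varprojlim B_N\subset\Pi$. Its centralizer is $Z(g)=\varprojlim Z(g_N)$. Cohomology takes inverse limits of profinite groups to direct limits, whether or not the transition maps are surjective (\cite{Se}, I.2.2). Hence
$$H^n(\Z_\ell\times Z(g),\Lambda)=\varinjlim_N H^n(\Z_\ell\times Z(g_N),\Lambda).$$
The classes $\mu_{g_N}^*a_N-\mathrm{pr}^*a_N$ form a compatible system, and by hypothesis their image in the limit is zero. So one of them is zero, which contradicts $g_N\in B_N$.
\end{proof}

\begin{lem}\label{centre}
Let $F\supset k$ be a field and let $g$ be a central element of $\G_F$. There is a tame $\ell$-henselian valuation $v$ of $F$ such that either $g\in I_v$ or $\G_{\kappa(v)}$ is procyclic.
\end{lem}

\begin{proof}
Consider the valuation rings $\OO$ of $F$ such that $1/\ell\in\OO$ and $1+\m\subset F^{*\ell}$. The field $F$ is one of them. The intersection of a chain of such rings is again one, because its maximal ideal is the union of their maximal ideals. By Zorn's lemma there is a minimal one, say $\OO_v$.

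Suppose that $g\notin I_v$ and that $\G_{\kappa(v)}$ is not procyclic. The image of $g$ generates a non-trivial central subgroup of $\G_{\kappa(v)}$. By \ref{rem}.\ref{EK}, the field $\kappa(v)$ has a non-trivial tame $\ell$-henselian valuation. The inverse image of its ring in $\OO_v$ is a strictly smaller valuation ring of $F$. It contains $1/\ell$, and its principal units are $\ell$-th powers, since this is so both for their residues in $\kappa(v)$ and for $1+\m_v$. This contradicts minimality.
\end{proof}

\begin{theo}\label{main}
Let $K$ be any field containing $k$, let $n\geq2$ and let $\alpha\in H^n(K,\Lambda)$. The following are equivalent:
\begin{itemize}
\item[(i)] $\alpha$ is induced from a finite group;
\item[(ii)] $\alpha$ is the inflation of an inert class of a finite quotient of $\G_K$;
\item[(iii)] $\alpha$ is unramified at every valuation of $K$ of residue characteristic different from $\ell$.
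\end{itemize}
\end{theo}

\begin{proof}
The implication (ii)$\Rightarrow$(i) is \ref{rem}.\ref{inert}.

\smallskip
(iii)$\Rightarrow$(ii). The class $\alpha\in H^n(\G_K,\Lambda)$ is inflated from some finite quotient. By Lemma \ref{comp}, it is enough to show that $\alpha$ is inert at each $g\in\G_K$. Let $F\subset K(\ell)$ be the fixed field of $Z(g)$. Then $\G_F=Z(g)$, and $g$ is central in this group. Let $v$ be the valuation of $F$ given by Lemma \ref{centre}.

The restriction of $v$ to $K$ is tame. By (iii) and \ref{rem}.\ref{res}(a), the class $\alpha_F$ is unramified at $v$. Since $v$ is $\ell$-henselian, this means that $\alpha|_{Z(g)}$ is inflated from $Z(g)/I_v=\G_{\kappa(v)}$.

If $g\in I_v$, then $\mu_g$ and $\mathrm{pr}$ induce the same map to $Z(g)/I_v$, so $\alpha$ is inert at $g$. Otherwise $\G_{\kappa(v)}$ is procyclic. As $n\geq2$, we then have $\alpha|_{Z(g)}=0$ by \ref{rem}.\ref{symb}, and again $\alpha$ is inert at $g$.

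\smallskip
(i)$\Rightarrow$(iii). Write $\alpha=a(E)$, where $a$ is an unramified invariant of a finite group $G$. Let $v$ be a tame valuation of $K$. By \ref{rem}.\ref{res}(b), we may replace $K$ by the fixed field of an $\ell$-Sylow subgroup of the absolute Galois group of its henselization. So we assume that $v$ is henselian and that $\G_K$ is the absolute Galois group of $K$. We will descend $E$ to a rational function field over a subfield with divisible value group.

Choose units $x_i\in\OO_v^*$ whose residues form a transcendence basis of $\kappa(v)$ over the residue field of $k$. Let $K_0$ be the algebraic closure of $k(x_i)_i$ in $K$. The valuation on $k(x_i)_i$ is the Gauss extension of $v|_k$, so its value group is the divisible group $v(k^*)$. Therefore
\begin{equation}\label{val}
v(K_0^*)=v(k^*).
\end{equation}
By Hensel's lemma, the residue field $\kappa_0$ of $K_0$ is separably closed in $\kappa(v)$. Since $\kappa(v)/\kappa_0$ is algebraic, it is purely inseparable, and the two fields have the same absolute Galois group. The field $K_0$ is henselian, being algebraically closed in $K$. It follows that the projection $\G_K\to\G_{\kappa(v)}$ factors through the absolute Galois group of $K_0$.

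Let $\rho:\G_K=I_v\times\G_{\kappa(v)}\to G$ be the homomorphism defining $E$. It is the product of two homomorphisms with commuting images. One factors through $\G_{\kappa(v)}$, hence is defined over $K_0$. The other factors through the Kummer characters of finitely many of the $t_j$, say $t_1,\dots,t_r$. So $E$ comes from a torsor $E_0$ over $K_0(t_1,\dots,t_r)$.

The values of $t_1,\dots,t_r$ are linearly independent modulo $v(k^*)$. Indeed, $\Gamma_v/v(k^*)$ is torsion-free, so a relation would give one with coprime coefficients, and hence a non-trivial relation in $\Gamma_v/\ell$. By (\ref{val}), the elements $t_1,\dots,t_r$ are therefore algebraically independent over $K_0$.

Now $a(E_0)$ is unramified at all discrete valuations of $K_0(t_1,\dots,t_r)$ trivial on $K_0$, so it comes from $H^n(K_0,\Lambda)$ (\cite{CT}, \S4.1). By (\ref{val}), every element of $K_0^*$ is a unit times an element of the divisible group $k^*$. Thus $H^n(K_0,\Lambda)$ is generated by symbols of units, and $\alpha$ is unramified at $v$.
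\end{proof}

\begin{rem}\label{first}
\begin{itemize}
\item[(i)] Let $K=k(X)$, with $X$ smooth and proper, and let $\alpha\in\nH^n(K,\Lambda)$. Then $\alpha$ is unramified at every valuation $v$ trivial on $k$. Indeed, by \cite{BO} it comes from the local ring of $X$ at the centre of $v$. It therefore comes from the henselization of $\OO_v$, whose cohomology is that of $\kappa(v)$. So the only conditions in Theorem \ref{main}(iii) come from valuations which are non-trivial on $k$. For $k=\Fb$ there are none.
\item[(ii)] The hypothesis $n\geq2$ is needed: an inert class of degree one is zero, whereas $\nH^1(K,\Lambda)$ need not vanish.
\end{itemize}
\end{rem}

\section{Varieties in characteristic zero}\label{ex}

\subsection{Good reduction}\label{good}

We use the Gersten conjecture in the following form, a consequence of \cite{Ge}, Theorem 1.2, and \cite{Vo}. Let $\mathcal X$ be an integral scheme, smooth over a discrete valuation ring in which $\ell$ is invertible. A class in the $n$-th cohomology of its function field with coefficients $\mu_{\ell^m}^{\otimes n}$, with zero residue at all points of codimension one, comes from each local ring of $\mathcal X$.

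\begin{theo}\label{gr}
Let $X$ be a smooth proper variety over $\Qb$. Suppose that $X$ has a smooth proper model over every valuation ring of $\Qb$ in which $\ell$ is invertible. Then every class in $\nH^n(\Qb(X),\Lambda)$, $n\geq2$, is induced from a finite $\ell$-group.
\end{theo}

\begin{proof}
Let $\alpha$ be such a class. We may assume that $\Lambda=\Z/\ell^m$, since $H^n(K,\Z/\ell^m)$ is the $\ell^m$-torsion of $H^n(K,\QZ)$ for every field $K$ containing $\Qb$. Let $v$ be a tame valuation of $\Qb(X)$. By Remark \ref{first}(i), we may assume that $v$ is non-trivial on $\Qb$.

There is a number field $k_0$ such that the model of $X$ at $v$ descends to a smooth proper scheme $\mathcal X$ over $\OO_v\cap k_0$, and such that $\alpha$ descends to a class unramified on the generic fibre of $\mathcal X$. Replace $k_0$ by an extension whose ramification index at $v$ is divisible by $\ell^m$. This kills the residue along the special fibre. Then $\alpha$ comes from the local ring of $\mathcal X$ at the centre of $v$. As in Remark \ref{first}(i), it is unramified at $v$. We conclude by Theorem \ref{main}.
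\end{proof}

\begin{rem}
The theorem applies to the Fermat hypersurfaces whose degree is a power of $\ell$, and to abelian varieties with complex multiplication for every $\ell$. For instance, let $E$ be the Fermat cubic curve and let $\ell\equiv1 \pmod 3$. The group $\nH^3(\Qb(E^3),\Z/\ell)$ is infinite, by Schoen's theorem \cite{Sc} and the Bloch--Ogus sequence. Each of its elements is induced from a finite $\ell$-group.
\end{rem}

\subsection{Classes which come from no finite group}\label{bad}

From now on $k=\C$, until the statement of Theorem \ref{c2}. Let $v_0$ be a valuation of rank one on $\C$. We define a valuation $w$ on $\C(u,u')$ by composing the Gauss extension of $v_0$ with the lexicographic valuation at the origin of $\kappa(v_0)(u,u')$. Its value group is $v_0(\C^*)\oplus\Z\,w(u)\oplus\Z\,w(u')$. By (\ref{exp}),
\begin{equation}\label{test}
\lambda\{u,u'\}\ \text{ is ramified at $w$ for every non-zero }\lambda\in\Lambda .
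\end{equation}
The same holds at any extension of $w$ with the same value group. The valuation $w$ is tame if $v_0$ is.

Let $E,E'$ be elliptic curves with invariants $j,j'$, and put $K=\C(E\times E')$. Let $N$ be a power of $\ell$. By the Kummer sequence and the K\"unneth formula, $\Br(E\times E')[N]$ is the image of $H^1(E,\Z/N)\otimes H^1(E',\Z/N)$. So each bilinear form $\phi:E[N]\times E'[N]\to\Z/N$ gives a class $\alpha_\phi\in H^2(K,\Z/N)\subset H^2(K,\QZ)$, and every $\ell$-primary Brauer class on $E\times E'$ arises in this way.

\begin{lem}\label{tate}
\begin{itemize}
\item[(i)] Suppose that $j,j'$ are algebraic. Let $v$ be a valuation of $K$ with $j,j'\in\OO_v$. Then every $\alpha_\phi$ is unramified at $v$.
\item[(ii)] Let $v_0$ be a valuation of rank one on $\C$ with $v_0(j)<0$ and $v_0(j')<0$. Let $\zeta\in E[N]$ and $\zeta'\in E'[N]$ generate the subgroups $\mu_N$ given by the Tate parametrizations at $v_0$. If $\phi(\zeta,\zeta')\neq0$, then $\alpha_\phi$ is ramified at a valuation of $K$ extending $v_0$.
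\end{itemize}
\end{lem}

\begin{proof}
(i) The curve $E$ has a smooth proper model $\mathcal E$ over $\OO_v\cap\Qb$. Torsion line bundles extend to $\mathcal E$, so every class in $H^1(E,\mu_N)$ extends to a $\mu_N$-torsor on $\mathcal E$ for the flat topology. By properness, the point of $E(K)$ given by the first projection extends to $\OO_v$. Hence the image of the class in $K^*/K^{*N}$ lies in $H^1_{\mathrm{fppf}}(\OO_v,\mu_N)=\OO_v^*/\OO_v^{*N}$. The same holds for $E'$. So $\alpha_\phi$ is a sum of symbols of units.

(ii) Let $L$ be the completion of $\C(u,u')$ for the Gauss extension of $v_0$. The valuation $w$ extends to $L$ with the same value group. The Tate parametrizations (\cite{Si}, Ch.\ V) send $(u,u')$ to an $L$-point of $E\times E'$. This point is generic, because a non-zero analytic function on $\mathbb G_m^2$ has non-zero Gauss norm. We obtain an embedding $K\subset L$.

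The Kummer class of the point $u\in E(L)$ in $H^1(L,E[N])$ is the image of $(u)\in H^1(L,\mu_N)$, and similarly for $u'$. Up to a unit of $\Z/N$, we therefore have
$$(\alpha_\phi)_L=\phi(\zeta,\zeta')\,\{u,u'\}.$$
By (\ref{test}) and \ref{rem}.\ref{res}(a), the class $\alpha_\phi$ is ramified at $w|_K$.
\end{proof}

\begin{theo}\label{ell}
\begin{itemize}
\item[(i)] All the $\ell$-primary classes in $\Br(E\times E)$ are induced from finite groups if and only if $j$ is integral over $\Z[1/\ell]$.
\item[(ii)] If $j$ and $j'$ are algebraically independent, then no non-zero $\ell$-primary class in $\Br(E\times E')$ is induced from a finite group.
\end{itemize}
\end{theo}

\begin{proof}
(i) If $j$ is integral over $\Z[1/\ell]$, it lies in the ring of every tame valuation. We apply Lemma \ref{tate}(i) and Theorem \ref{main}.

Otherwise there is a tame valuation $v_0$ of rank one on $\C$ with $v_0(j)<0$. If $j$ is algebraic, we extend a $p$-adic valuation with $p\neq\ell$. If $j$ is transcendental, we extend the valuation at infinity of $\Q(j)$. We then apply Lemma \ref{tate}(ii) to a form with $\phi(\zeta,\zeta)\neq0$, and Theorem \ref{main}.

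(ii) Suppose that $\alpha_\phi$ is induced from a finite group. Choose $v_0$ of rank one, trivial on $\Qb$, with $v_0(j)<0$ and $v_0(j')<0$. The curves have models over $\Qb(j,j')$. Since the modular curve $Y_0(N)$ is geometrically irreducible, the group $\mathrm{Aut}(\C/\Qb(j,j'))$ acts transitively on the pairs consisting of a cyclic subgroup of order $N$ in $E$ and one in $E'$. So every such pair is the pair of subgroups $\mu_N$ at some conjugate of $v_0$. By Theorem \ref{main} and Lemma \ref{tate}(ii), the form $\phi$ vanishes on each of these pairs. Hence $\phi=0$.
\end{proof}

The failure persists for unirational varieties. The construction of the unramified class below is of the type introduced by Colliot-Th\'el\`ene and Ojanguren \cite{CTO}, and the equation is a variant of the one used by Hassett, Pirutka and Tschinkel \cite{HPT}.

\begin{prop}\label{uni}
Let $K$ be the function field of the complex fourfold
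$$x\,r^2+y\,s^2+xy\,t^2=9(x^2+y^2+1)^2+xy .$$
Then $K$ is unirational. The class $\alpha=\{x,y\}$ lies in $\nH^2(K,\Z/2)$ and is not induced from any finite group.
\end{prop}

\begin{proof}
Let $F$ be the right-hand side of the equation. The field $K$ is the function field of the quadric $Q$ over $\C(x,y)$ defined by the form $\langle x,y,xy,F\rangle$. This form is isotropic over $\C(\sqrt x,y)$, so $K$ is unirational.

Let $v$ be a discrete valuation of $K$ trivial on $\C$, with completion $K_v$, and let $c$ be its centre on $\mathbb P^2$. We use homogeneous coordinates $(x:y:z)$, and put $P=x^2+y^2+z^2$. Then $F$ is, up to a square, the function $9+xyz^2/P^2$. There are three cases.
\begin{itemize}
\item If $xyz$ does not vanish at $c$, then $\alpha$ is a symbol of units.
\item If $xyz$ vanishes at $c$ and $P$ does not, then $F$ is a square in $K_v$. So $\langle x,y,xy,1\rangle$ is isotropic over $K_v$, and $\alpha$ vanishes there.
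\item If both vanish, then $c$ is a closed point at which exactly one coordinate is zero. The ratio $b$ of the other two is a unit with residue in $\C$, hence a square in $K_v$. The class $\alpha=\{x/z,y/z\}$ can be written as a symbol with entry $b$, so it vanishes over $K_v$.
\end{itemize}
Thus $\alpha\in\nH^2(K,\Z/2)$.

Now let $v_0$ be an extension of the $3$-adic valuation to $\C$, of rank one. Let $w$ be the valuation of $\C(x,y)$ defined as in (\ref{test}), and let $M$ be the henselization at $w$. Since $v_0(9)>0$, we have $F/xy\in1+\m_w$, so $F/xy$ is a square in $M$. Hence $Q$ has an $M$-point, and $M(Q)$ is purely transcendental over $M$. A Gauss extension of $w$ to $M(Q)$ has the same value group as $w$, so $\{x,y\}$ is ramified there. Its restriction to $K$ is a valuation of residue characteristic $3$ at which $\alpha$ is ramified. We conclude by Theorem \ref{main}.
\end{proof}

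\subsection{Link with groups of class two}\label{two}

The groups in \cite{BT14} are central extensions of abelian groups. For these groups the valuations of residue characteristic $\ell$, which play no role in Theorem \ref{main}, have to be taken into account. In the next statement $k$ is again arbitrary.

\begin{theo}\label{c2}
Let $K\supset k$ be a field, let $n\geq2$ and let $\alpha\in H^n(K,\Lambda)$.
\begin{itemize}
\item[(i)] Suppose that $\alpha$ is unramified at every valuation of $K$. Then $\alpha$ is the inflation of an inert class $a$ of a finite quotient $G$ of $\G_K$ of class two. One can take $a$ to be inflated from the abelianization of $G$.
\item[(ii)] Conversely, a class in $H^2(K,\QZ)$ which is induced from a finite $\ell$-group of class two is unramified at every valuation of $K$.
\end{itemize}
\end{theo}

For $k=\Fb$ and $K$ the function field of a smooth proper variety, part (i) and Remark \ref{first}(i) give back the theorem of \cite{BT14}. In characteristic zero we obtain the following.

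\begin{cor}\label{ec2}
Let $E$ be a complex elliptic curve. All the $\ell$-primary classes in $\Br(E\times E)$ are induced from $\ell$-groups of class two if and only if $j(E)$ is an algebraic integer.
\end{cor}

\begin{proof}
Argue as for Theorem \ref{ell}(i), allowing valuations of every residue characteristic, and use Theorem \ref{c2} in place of Theorem \ref{main}.
\end{proof}

\begin{cor}
For every prime $\ell$ there are a finite $\ell$-group $G$ and a class $a\in B_0(G)$ with the following property. The image of $a$ in $\Br(k(V)^G)$ is induced from an $\ell$-group of class two for $k=\Fb$, for every $p\neq\ell$, but not for $k=\C$.
\end{cor}

\begin{proof}
Take $E$ with $j(E)=1/\ell$, and let $v_0$ be an $\ell$-adic valuation of rank one on $\C$. Choose $\phi$ with $\phi(\zeta,\zeta)\neq0$. By Lemma \ref{tate}(i) and Theorem \ref{main}, the class $\alpha_\phi\in H^2(K,\QZ)$ is the value of some $a\in B_0(G)$ on a torsor $T$ over $K=\C(E\times E)$, where $G$ is an $\ell$-group.

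Let $L\supset K$ and $w$ be as in the proof of Lemma \ref{tate}(ii). By (\ref{test}), the class $\alpha_\phi$ is ramified at a Gauss extension of $w$ to $L(V_T)$. By \ref{rem}.\ref{inv}, the image of $\alpha_\phi$ in this field is also the image of $a\in\Br(\C(V)^G)$. So $a$ is ramified at some valuation of $\C(V)^G$, and Theorem \ref{c2}(ii) applies.

Over $\Fb$ all valuations are tame. By Theorem \ref{main} the class $a$ is unramified at all of them, and Theorem \ref{c2}(i) applies.
\end{proof}

\bigskip
\noindent\textit{Proof of Theorem \ref{c2}.}
(i) Let $\mathcal C=\G_K/[[\G_K,\G_K],\G_K]$, where commutator subgroups are closed. For $x\neq0,1$ and $m\geq 1$, the class $(x)\cup(1-x)\in H^2(\A_K,\Z/\ell^m)$ vanishes on $\G_K$. So $\G_K\to\A_K$ lifts to the corresponding central extension of $\A_K$. That extension has class two, so the lift factors through $\mathcal C$, and the class already vanishes on $\mathcal C$. This has two consequences.
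\begin{itemize}
\item Cup products of Kummer characters define a map $K^M_n(K)\otimes\Lambda\to H^n(\mathcal C,\Lambda)$. Let $\tilde\alpha$ be the image of $\alpha$. It inflates to $\alpha$ on $\G_K$, and it is inflated from a finite abelian quotient of $\mathcal C$.
\item If two elements of $\mathcal C$ commute, their images $f,h\in\A_K$ satisfy (\ref{cpair}). To see this, pull back the Steinberg classes along the resulting map $\Z_\ell^2\to\mathcal C$.
\end{itemize}
By Lemma \ref{comp}, it is enough to show that $\tilde\alpha$ is inert at each $g\in\mathcal C$. Let $f\in\A_K$ be the image of $g$, and let $H\subset\A_K$ be the image of $Z(g)$. We claim that there is a valuation $v$ of $K$ such that all elements of $H$ vanish on $1+\m_v$, and such that one of the following holds:
\begin{itemize}
\item[(A)] $f$ vanishes on $\OO_v^*$;
\item[(B)] the image of $H$ in $\Hom(\OO_v^*,\Z_\ell)$ is isomorphic to $\Z_\ell$.
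\end{itemize}

Granting the claim, we use that $\alpha$ is unramified at $v$. Symbols with an entry in $1+\m_v$ vanish on $Z(g)$, so $\tilde\alpha|_{Z(g)}$ is a sum of cup products of $n$ characters attached to units. In case (A) these characters vanish at $g$, so each has the same pull-back under $\mu_g$ and $\mathrm{pr}$. In case (B) they all factor through one quotient $\Z_\ell$ of $Z(g)$, so $\tilde\alpha|_{Z(g)}=0$ because $n\geq2$. In both cases $\tilde\alpha$ is inert at $g$.

We now prove the claim. Arguments of this kind appear in \cite{BT02} and \cite{To}.

Suppose first that $f$ vanishes on the units of some valuation $v$. Then $f$ factors through $\Gamma_v$. After coarsening $v$, we may assume that $f$ vanishes on no non-zero convex subgroup of $\Gamma_v$. Let $h\in H$ and let $x\in\m_v$ be non-zero. We have $f(1-x)=0$. If $f(x)\neq0$, then (\ref{cpair}) gives $h(1-x)=0$. If $f(x)=0$, there is $y$ with $0<v(y)<v(x)$ and $f(y)\neq0$; otherwise $f$ would vanish on the convex subgroup generated by $v(x)$. Put $y'=(x-y)/(1-y)$. Then $v(y')=v(y)$ and $1-x=(1-y)(1-y')$, so $h(1-x)=0$ by the previous case. Thus (A) holds.

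Suppose next that $f$ vanishes on the units of no valuation. Let $\Sigma$ be the set of valuation rings $\OO$ of $K$ with $f(1+\m)=0$. It contains $K$. We show that $\Sigma$ is totally ordered by inclusion. If $\OO,\OO'\in\Sigma$ were incomparable, they would induce independent non-trivial valuations on the residue field of the valuation ring $\OO''=\OO\OO'$. By the approximation theorem we would have $\OO''^{*}=(1+\m)(1+\m')$, and $f$ would vanish on $\OO''^*$.

Let $\OO_v$ be the intersection of the rings in $\Sigma$. Its maximal ideal is the union of their maximal ideals, so $f(1+\m_v)=0$. Let $h\in H$. By \ref{rem}.\ref{pairs}, the restrictions of $f$ and $h$ to $\OO^*$ are linearly dependent for some $\OO\in\Sigma$. The restriction of $f$ is non-zero, so $h$ is a $\Q_\ell$-multiple of $f$ on $\OO^*$. Since $1+\m_v\subset\OO_v^*\subset\OO^*$, it follows that $h$ vanishes on $1+\m_v$ and is a multiple of $f$ on $\OO_v^*$. Thus the image of $H$ in $\Hom(\OO_v^*,\Z_\ell)$ is a compact torsion-free $\Z_\ell$-module of rank one, and (B) holds.

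\smallskip
(ii) Here $\Lambda=\QZ$. By the example in \ref{rem}.\ref{inert}, we have $\alpha=\rho^*a$ for some $\rho:\G_K\to G$ and $a\in B_0(G)$, where $G$ has class two. Let $Z$ be the centre of $G$, and put $A=G/Z$. This group is abelian.

Let $\widetilde G$ be the central extension of $G$ by $\Lambda$ with class $a$. Since $a\in B_0(G)$, the inverse image of $Z$ is central in $\widetilde G$. As $\Lambda$ is divisible, this inverse image splits as $\Lambda\times Z$. Dividing by the factor $Z$ shows that $a$ is inflated from a class $b\in H^2(A,\Lambda)$.

Let $v$ be a valuation of $K$. Let $f,h\in\A_K$ be such that $f$ vanishes on $\OO_v^*$ and $h$ vanishes on $1+\m_v$. Then (\ref{cpair}) holds. Indeed, if $v(x)>0$ or $v(1-x)>0$, then $f$ and $h$ both vanish on one of $x$, $1-x$. If $v(x)<0$, each of them takes the same value on $x$ and $1-x$. In the remaining case $f$ vanishes on both $x$ and $1-x$. So the formula
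$$\{x,y\}\mapsto f(x)h(y)-f(y)h(x)$$
defines a homomorphism $f\wedge h:H^2(K,\Lambda)\to\Lambda$.

Choose $\sigma,\tau\in G$ lifting the images of $f,h$ in $A$. For $c\in H^2(A,\Lambda)$, let $\langle\ ,\ \rangle_c$ be the commutator pairing of the corresponding central extension. Computing on $\A_K$, we find, up to a fixed sign,
\begin{equation}\label{comm}
(f\wedge h)(\rho^*c)=\langle\sigma,\tau\rangle_c .
\end{equation}
For a character $\psi:Z\to\Lambda$, let $c_\psi\in H^2(A,\Lambda)$ be the push-out of the extension $G$ by $\psi$. It vanishes on $G$, so $\rho^*c_\psi=0$. By (\ref{comm}) we get $\psi([\sigma,\tau])=0$ for all $\psi$, that is, $\sigma$ and $\tau$ commute. Since $a\in B_0(G)$, this gives $\langle\sigma,\tau\rangle_b=0$. Applying (\ref{comm}) to $b$, we obtain
$$(f\wedge h)(\alpha)=0 .$$

It remains to read off the coefficients in (\ref{exp}). Let $f_j\in\A_K$ be the element which vanishes on $\OO_v^*$ and satisfies $f_j(t_i)=\delta_{ij}$. Taking $(f,h)=(f_i,f_j)$ gives $\alpha_{\{i,j\}}=0$. Every homomorphism $\bar h:\kappa(v)^*\to\Z_\ell$ extends to an element $h\in\A_K$ which vanishes on $1+\m_v$ and on all the $t_i$. Taking $(f_j,h)$ gives $\bar h(\alpha_{\{j\}})=0$. These homomorphisms are exactly the maps from the $\ell$-primary torsion group $\kappa(v)^*\otimes\Lambda$ to $\Lambda$, so they separate its elements. Hence $\alpha_{\{j\}}=0$ for all $j$, and $\alpha$ is unramified at $v$.\qed

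\begin{thebibliography}{GMS}

\bibitem[BM]{BM} S. Blinstein and A. Merkurjev, \emph{Cohomological invariants of algebraic tori}, Algebra Number Theory 7 (2013).

\bibitem[BO]{BO} S. Bloch and A. Ogus, \emph{Gersten's conjecture and the homology of schemes}, Ann. Sci. \'Ec. Norm. Sup. 7 (1974).

\bibitem[Bo]{Bo} F. Bogomolov, \emph{The Brauer group of quotient spaces of linear representations}, Izv. Akad. Nauk SSSR Ser. Mat. 51 (1987).

\bibitem[BT1]{BT02} F. Bogomolov and Y. Tschinkel, \emph{Commuting elements in Galois groups of function fields}, in Motives, polylogarithms and Hodge theory, International Press, 2002.

\bibitem[BT2]{BT14} F. Bogomolov and Y. Tschinkel, \emph{Universal spaces for unramified Galois cohomology}, in Brauer groups and obstruction problems, Progr. Math. 320, 2017; arXiv:1408.0392.

\bibitem[CT]{CT} J.-L. Colliot-Th\'el\`ene, \emph{Birational invariants, purity and the Gersten conjecture}, Proc. Sympos. Pure Math. 58.1, 1995.

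\bibitem[CTO]{CTO} J.-L. Colliot-Th\'el\`ene and M. Ojanguren, \emph{Vari\'et\'es unirationnelles non rationnelles: au-del\`a de l'exemple d'Artin et Mumford}, Invent. Math. 97 (1989).

\bibitem[Ef]{Ef} I. Efrat, \emph{Valuations, orderings, and Milnor $K$-theory}, Math. Surveys Monogr. 124, AMS, 2006.

\bibitem[EK]{EK} A. J. Engler and J. Koenigsmann, \emph{Abelian subgroups of pro-$p$ Galois groups}, Trans. Amer. Math. Soc. 350 (1998).

\bibitem[EN]{EN} A. J. Engler and J. B. Nogueira, \emph{Maximal abelian normal subgroups of Galois pro-$2$-groups}, J. Algebra 166 (1994).

\bibitem[EP]{EP} A. J. Engler and A. Prestel, \emph{Valued fields}, Springer, 2005.

\bibitem[GMS]{GMS} S. Garibaldi, A. Merkurjev and J.-P. Serre, \emph{Cohomological invariants in Galois cohomology}, Univ. Lecture Ser. 28, AMS, 2003.

\bibitem[Ge]{Ge} T. Geisser, \emph{Motivic cohomology over Dedekind rings}, Math. Z. 248 (2004).

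\bibitem[HPT]{HPT} B. Hassett, A. Pirutka and Y. Tschinkel, \emph{Stable rationality of quadric surface bundles over surfaces}, Acta Math. 220 (2018).

\bibitem[Ko]{Ko} J. Koenigsmann, \emph{Encoding valuations in absolute Galois groups}, in Valuation theory and its applications II, Fields Inst. Commun. 33, 2003.

\bibitem[Pe]{Pe} E. Peyre, \emph{Unramified cohomology of degree 3 and Noether's problem}, Invent. Math. 171 (2008).

\bibitem[Sa]{Sa} D. Saltman, \emph{Noether's problem over an algebraically closed field}, Invent. Math. 77 (1984).

\bibitem[Sc]{Sc} C. Schoen, \emph{Complex varieties for which the Chow group mod $n$ is not finite}, J. Algebraic Geom. 11 (2002).

\bibitem[Se]{Se} J.-P. Serre, \emph{Cohomologie galoisienne}, Lecture Notes in Math. 5, 5th edition, Springer, 1994.

\bibitem[Si]{Si} J. Silverman, \emph{Advanced topics in the arithmetic of elliptic curves}, Grad. Texts in Math. 151, Springer, 1994.

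\bibitem[To]{To} A. Topaz, \emph{Commuting-liftable subgroups of Galois groups II}, J. reine angew. Math. 730 (2017).

\bibitem[Vo]{Vo} V. Voevodsky, \emph{On motivic cohomology with $\Z/l$-coefficients}, Ann. of Math. 174 (2011).

\end{thebibliography}
\end{document}
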